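\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
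\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Calabi--Yau structures on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\SU(n)$-structure on an open manifold is homotopic to a torsion-free one whose Ricci-flat metric, in general incomplete, has holonomy exactly $\SU(n)$. We also determine the possible periods of the holomorphic volume form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $\SU(n)$ entered Riemannian geometry in the 1950s, through Berger's list of holonomy groups and through the Calabi conjecture. Yau's solution of that conjecture \cite{Yau78} produced compact manifolds with this holonomy, and complete noncompact examples followed in the work of Calabi \cite{Cal79} and Tian--Yau \cite{TY90}. These constructions start from complex manifolds of a very special kind. The present article starts from a smooth open manifold and does not ask for completeness. It turns out that the tangent bundle is then the only obstruction.

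An \emph{$\SU(n)$-structure} on a manifold of dimension $2n$ is a pair $(\omega,\Omega)$, consisting of a real $2$-form and a complex $n$-form, that is linearly isomorphic at each point to the standard pair on $\C^n$. The form $\Omega$ determines an almost complex structure, for which $\omega$ is a positive $(1,1)$-form. A torsion-free $\SU(n)$-structure, or \emph{Calabi--Yau structure}, is subject to three equations:
\begin{itemize}
\item \emph{integrability}: $d\Omega=0$, so that $\Omega$ is a holomorphic volume form on a complex manifold;
\item \emph{the K\"ahler condition}: $d\omega=0$;
\item \emph{the Monge--Amp\`ere equation}: $\omega^n=2^{-n}n!\,i^{n^2}\Omega\wedge\overline\Omega$.
\end{itemize}
Its metric is Ricci-flat, with holonomy contained in $\SU(n)$. The integrability problem of Gromov and Haefliger \cite{Gro69,Hae71,Gro86} asks which geometric structures exist on an open manifold as soon as they exist on its tangent bundle. We consider its Calabi--Yau case: \emph{is every $\SU(n)$-structure on an open manifold homotopic to a torsion-free one?}

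For symplectic structures the problem was solved by Gromov \cite{Gro69}. For complex structures, Landweber \cite{Lan74} and Adachi \cite{Ada79} treated manifolds whose homotopy dimension is at most about half of the dimension. The general case was settled only in the recent preprint \cite{GLA26}, which shows that every almost complex structure on an open manifold is homotopic to an integrable one. That statement does not give even the first of the three equations, since a topologically trivial canonical bundle need not be holomorphically trivial.\footnote{The Oka principle is not available: a manifold with homology above the middle degree has no Stein structure.} The third equation is a determined elliptic equation, to which Gromov's theorem on open relations does not apply. When the $\SU(n)$-bundle is trivial, as it always is for $n=2$, one can immerse the manifold in a ball and pull back. We know of no earlier result covering all $\SU(n)$-structures for any $n\geq3$.

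We answer the question for every $n$. The article is organized as follows.
\begin{itemize}
\item In \S\ref{ss:2}, we introduce Haefliger structures with a transverse holomorphic volume form. Combining Landweber's method \cite{Lan74} with Moser's \cite{Mos65}, we show that the classifying space of framed ones is $(n-1)$-connected.
\item In \S\ref{ss:3}, we collect the stable obstruction theory that this connectivity makes available; compare \cite{CJ98,KW07}.
\item In \S\ref{ss:4} and \S\ref{ss:5}, we construct holomorphic volume forms and find their periods. The models are foliations by orbits of tori that are $p$-adically close to a maximal torus of the structure group.
\item In \S\ref{ss:6} and \S\ref{ss:7}, we solve the Monge--Amp\`ere equation on an arbitrary open complex manifold, after pulling back by a self-immersion. Gromov's theorem supplies subsolutions, and a theorem of Guan--Li \cite{GL10} turns them into solutions on compact pieces. These converge, by a theorem of Savin \cite{Sav07}, if the handles are made thin enough.
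\end{itemize}

Holomorphic Haefliger structures, torus actions and parametrized spectra also figure in \cite{GLA26}, and we claim no priority for this circle of ideas. The theorem of \cite{GLA26} is used only in Corollary \ref{co:ke}. Our torus foliations are of the kind studied by Cox \cite{Cox95} and Meersseman \cite{Mee00}. The use of finite subgroups to control torsion goes back to Bott--Heitsch \cite{BH72} and, together with the transfer, to Milnor \cite{Mil83}.

Here is the main result.

\begin{theorem}\label{th:main}
Let $M$ be an open manifold of dimension $2n\geq4$ with an $\SU(n)$-structure, and let $\pi\colon P\to M$ be the corresponding principal $\SU(n)$-bundle.
\begin{enumerate}
\item The given structure is homotopic to a Calabi--Yau structure $(\omega,\Omega)$ with holonomy group exactly $\SU(n)$. One may take $\Omega$ exact, and $[\omega]$ equal to any given real linear combination of integral classes.\footnote{This allows every class in $\rH^2(M,\R)$ when $\rH_2(M,\Z)$ is finitely generated.}
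\item A class $a\in\rH^n(M,\C)$ equals $[\Omega]$ for some Calabi--Yau structure homotopic to the given one if and only if $a$ lies in the image of integration along the fibres
\[
\pi_*\colon\rH^{n+n^2-1}(P,\C)\to\rH^n(M,\C).
\]
In that case the holonomy group can again be taken to be $\SU(n)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
An open manifold of dimension $2n\geq4$ admits a Riemannian metric with holonomy group $\SU(n)$ if and only if it admits an almost complex structure with $c_1=0$ in $\rH^2(M,\Z)$.
\end{corollary}

\begin{remark}
Completeness cannot be added. For instance, a complete noncompact manifold with holonomy $\SU(n)$ has only one end, by the Cheeger--Gromoll splitting theorem. Also, Theorem \ref{th:main} is an existence statement: we do not prove a parametric h-principle.
\end{remark}

\subsubsection*{Notation}
\begin{itemize}
\item Throughout, $n\geq2$. An \emph{open manifold} is a connected noncompact manifold without boundary. If its dimension is $2n$, it carries a proper Morse function $h\geq0$ with no critical point of index $2n$ (see \cite{Phi67}). In particular, it has the homotopy type of a CW complex of dimension at most $2n-1$.
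\item We write $dz\coloneqq dz_1\wedge\dots\wedge dz_n$.
\item For a compact Lie group $G$, we do not distinguish between $G$-bundles and $G_\C$-bundles in homotopical statements. In particular, the homotopy class of $(\omega,\Omega)$ is determined by that of $\Omega$.
\item We write $\mathbb S$ for the sphere spectrum and $HA$ for the Eilenberg--MacLane spectrum of a discrete abelian group $A$. Cohomology with unspecified coefficients is rational.
\end{itemize}

\section{Haefliger structures with a holomorphic volume form}\label{ss:2}

This section sets up the classifying space and proves its basic connectivity. We use Gromov's theorem in the following form.

\begin{theorem}[\cite{Gro69}; {\cite[\S7.2]{EM02}}]\label{th:gromov}
Let $Z$ and $E$ be manifolds, and let $\mathcal R\subseteq J^k(Z,E)$ be an open subset invariant under local diffeomorphisms of $Z$. Let $A\subseteq Z$ be a closed, possibly empty, domain with smooth boundary such that no component of $Z\setminus A$ is relatively compact in $Z$. Then every section of $\mathcal R$ that is the $k$-jet of a map near $A$ is homotopic in $\mathcal R$, relative to $A$, to the $k$-jet of a map $Z\to E$.
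\end{theorem}

Fix an integer $r\geq0$ and put $G\coloneqq\SU(n)\times\mathrm U(1)^r$. The second factor serves only to prescribe the K\"ahler class.

\begin{definition}
Let $\Gamma$ be the \'etale groupoid over $\C^n$ whose arrows are the germs of pairs $(g,\gamma)$, where $g$ is a local biholomorphism preserving $dz$ and $\gamma$ is a holomorphic map to $(\C^\times)^r$. Composition is given by
\[
(g,\gamma)(g',\gamma')=(g\circ g',(\gamma\circ g')\gamma').
\]
A \emph{$\Gamma$-structure} on a space $Z$ is a $\Gamma$-valued cocycle on an open cover $\{Z_\alpha\}$, up to equivalence. It includes maps $p_\alpha\colon Z_\alpha\to\C^n$. It is \emph{regular} if $Z$ is a manifold and the $p_\alpha$ are submersions.
\end{definition}

A regular $\Gamma$-structure on a manifold of dimension $2n$ amounts to a complex structure, a holomorphic volume form and $r$ holomorphic line bundles. The homomorphism $(g,\gamma)_z\mapsto(dg_z,\gamma(z))$ attaches to every $\Gamma$-structure a $G_\C$-bundle, called its \emph{normal bundle}. We recall two facts from \cite{Hae71}.
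\begin{itemize}
\item Concordance classes of $\Gamma$-structures are classified by a space $B\Gamma$, and the normal bundle is classified by a map $\nu\colon B\Gamma\to BG$. The homotopy fibre $F$ of $\nu$ classifies $\Gamma$-structures with trivialized normal bundle. We take $F$ to be the total space of the normal $G$-bundle, so that $B\Gamma\simeq EG\times_GF$.
\item Every $\Gamma$-structure on a manifold $Z$ is pulled back from a regular one on a manifold $E$, its \emph{graph}. One obtains $E$ by gluing neighbourhoods of the graphs of the $p_\alpha$ in $Z_\alpha\times\C^n$. If $Z$ is real analytic, then so are $E$ and its local submersions.
\end{itemize}

The holomorphic de Rham complex of $\C^n$ is a $\Gamma$-equivariant resolution of the constant sheaf, and $dz$ is an invariant closed section of it. This defines a class
\[
v\in\rH^n(B\Gamma,\C).
\]
For a regular structure, $v$ is the de Rham class of the form given locally by $p_\alpha^*dz$.

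\begin{lemma}\label{le:realize}
Let $M$ be an open manifold of dimension $2n$ with an $\SU(n)$-structure and complex line bundles $\cL_1,\dots,\cL_r$. Let $s\colon M\to B\Gamma$ be a lift of the resulting map $M\to BG$. Then $M$ has a complex structure with a holomorphic volume form $\Omega$ in the given homotopy class, such that $[\Omega]=s^*v$ and every $\cL_j$ admits a holomorphic structure.
\end{lemma}

\begin{proof}
Let $M\to E$ be the map to the graph of the $\Gamma$-structure $s$. The lift identifies $TM$ with the pullback of the normal bundle of the foliation of $E$. This gives a section of the open invariant relation in $J^1(M,E)$ that expresses transversality to the leaves. Apply Theorem \ref{th:gromov}, and pull back the regular structure of $E$ by the resulting transverse map.
\end{proof}

\begin{lemma}\label{le:connected}
The space $F$ is $(n-1)$-connected, and the homomorphism $v\colon\pi_n(F)\to\C$ has an additive section.
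\end{lemma}

\begin{proof}
Take a $\Gamma$-structure with trivialized normal bundle on $S^k$, where $0\leq k\leq n-1$. We must deform it, together with its trivialization, to the constant one.

Extend it to a tubular neighbourhood $Z$ of $S^k$ in $\R^n$, and let $E$ be its graph. Consider the condition on a map $f\colon Z\to E$ that $df$ induce an isomorphism from $TZ\otimes\C$ to the normal bundle of the foliation. This relation is open and invariant, and the trivialization provides a section of it. Theorem \ref{th:gromov} gives a solution $f$, which we may take real analytic by approximation. The compositions of $f$ with the local submersions of $E$ then extend to local biholomorphisms of $\C^n$.

After a concordance, our structure is therefore the restriction of one on a neighbourhood $W$ of $S^k$ in $\C^n$, given by the standard complex structure, a holomorphic volume form $\Omega$ and $r$ holomorphic line bundles. Moreover, its unimodular frame is homotopic, through $\GL_n(\C)$-frames, to the coordinate frame $\partial=(\partial_1,\dots,\partial_n)$. We take $W$ to be a thin tube, which is Stein and retracts to $S^k$. The trivializations of the line bundles are homotopic to holomorphic ones by the Oka principle, so the line bundles can be discarded.

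Evaluate $\Omega$ on the homotopy of frames and take the continuous logarithm that starts at $0$. We obtain a holomorphic function $w$ on $W$ such that $\Omega=e^wdz$, and such that our frame is homotopic through unimodular frames to $e^{-w/n}\partial$.

Shrink $W$ so that $w$ is bounded. Put $\Omega_j\coloneqq e^{jw/l}dz$ for $0\leq j\leq l$, with $l$ so large that $|w|/l<1/4$. Since $W$ is Stein and $\rH^n(W,\C)=0$, we have $\Omega_{j+1}-\Omega_j=d\beta_j$ with $\beta_j$ holomorphic. The holomorphic $n$-form
\[
\Omega_j+d(t\beta_j)\qquad\text{on }W\times\{t\in\C:|t|<2\}
\]
is closed and restricts to a volume form on every slice. It is thus locally the pullback of $dz$ under a holomorphic submersion, and defines a concordance from $\Omega_j$ to $\Omega_{j+1}$. Along these concordances the volume form is $e^{w_t}dz$ for a continuous path $w_t$ from $w$ to $0$, and we carry along the frames $e^{-w_t/n}\partial$. We arrive at the structure with the single chart $S^k\subseteq\C^n$ and the coordinate frame. Contracting $\C^n$ makes it constant. This proves the first assertion.

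Translations preserve the coordinate frame, so they give a map $BV\to F$, where $V$ is the discrete group $\C^n$. On $\rH_n(BV,\Z)=\bigwedge^n_\Z V$, the class $v$ is the determinant. Hence $c\mapsto ce_1\wedge e_2\wedge\dots\wedge e_n$ gives a section $\C\to\rH_n(F,\Z)=\pi_n(F)$.
\end{proof}

\section{Stable sections}\label{ss:3}

In this section we record some facts from fibrewise stable homotopy theory, for which \cite{CJ98} is a general reference.

\begin{definition}
Let $Y\to Z$ be a fibration over a connected CW complex. A \emph{stable section} is a section of the parametrized spectrum $z\mapsto\Sigma^\infty(Y_z)_+$. Denote by $\cS(Y/Z)$ the group of homotopy classes of stable sections.
\end{definition}

The group $\cS(Y/Z)$ is a module over the stable cohomotopy ring $\cS(Z/Z)$, and it has a linear augmentation to that ring. A class $y\in\rH^j(Y,A)$ is a fibrewise map to $\Sigma^jHA$. Composing it with $\sigma\in\cS(Y/Z)$ gives a class $\sigma^*y\in\rH^j(Z,A)$. The integer $\sigma^*1$ is the \emph{degree} of $\sigma$.

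\begin{lemma}\label{le:destabilize}
Suppose that $\dim Z\leq2n-1$ and that the fibres of $Y\to Z$ are $(n-1)$-connected. Then every element of $\cS(Y/Z)$ with augmentation $1$ comes from a section of $Y\to Z$. If $Z$ is finite, a section exists as soon as there is a stable section of degree $1$.
\end{lemma}

\begin{proof}
Let $Y'_z$ be the homotopy fibre of $\Omega^\infty\Sigma^\infty(Y_z)_+\to\Omega^\infty\mathbb S$ over the unit. An element with augmentation $1$ comes from a section of $Y'$. After a base point of $Y_z$ is chosen, the natural map $Y_z\to Y'_z$ becomes $Y_z\to\Omega^\infty\Sigma^\infty Y_z$, which is $(2n-1)$-connected by the Freudenthal theorem. So every section of $Y'$ lifts to $Y$ up to homotopy.

If $Z$ is finite, the elements of degree $0$ in $\cS(Z/Z)$ are nilpotent. The augmentation of a stable section of degree $1$ is then a unit, and we may divide by it.
\end{proof}

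\begin{notation}\label{no:stable}
Let $B$ be the $(2n-1)$-skeleton of a CW model of $BG$ of finite type. Put
\[
m\coloneqq n-1+r,\qquad G'\coloneqq\SU(n+m)\times\mathrm U(1)^r\supseteq G,\qquad R\coloneqq\rH^*(BG').
\]
Thus $m$ is the rank of $G$, and the map $BG\to BG'$ is $(2n+1)$-connected. For a space $Y$ with a map to $BG'$, we write $\cS(Y)$ for the group of stable sections of its homotopy pullback to $B$. The fibres $Y_b$ of this pullback are equivalent to the total space of the principal $G'$-bundle over $Y$.
\end{notation}

\begin{lemma}\label{le:rational}
Let $Y$ be a connected space of finite rational type over $BG'$. Suppose that there are homogeneous classes $y_i$ such that $\bigoplus_iRy_i\to\rH^*(Y)$ is bijective in degrees at most $2n+1$. Then $\sigma\mapsto\sigma^*$ is an isomorphism
\[
\cS(Y)_\Q\xrightarrow{\sim}\Hom_R(\rH^*(Y),\rH^*(B)),
\]
where the right-hand side consists of degree-preserving maps.
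\end{lemma}

\begin{proof}
We use the Eilenberg--Moore spectral sequence for $Y_b$. The generators of $R$ have degree at least $2$. So for $s\geq1$, the group $\mathrm{Tor}^R_s(\rH^*(Y),\Q)$ lies in internal degrees at least $2n+2s$, hence in total degrees at least $2n+1$. It follows that the $y_i$ restrict to a basis of $\rH^*(Y_b)$ in degrees at most $2n$.

The $y_i$ therefore define a map from $H\Q\wedge(Y_b)_+$ to the constant family $\prod_i\Sigma^{\deg y_i}H\Q$ that is bijective on homotopy groups in degrees at most $2n$. As $B$ is finite of dimension at most $2n-1$, the map $\sigma\mapsto(\sigma^*y_i)_i$ identifies $\cS(Y)_\Q$ with $\prod_i\rH^{\deg y_i}(B)$. Evaluation on the $y_i$ identifies the right-hand side with the same space.
\end{proof}

\begin{lemma}\label{le:lift}
Let $Y_1\to Y_2$ be a map over $BG'$.
\begin{enumerate}
\item If it is $2n$-connected, then $\cS(Y_1)\to\cS(Y_2)$ is surjective.
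\item If it induces an isomorphism on homology modulo every prime, then the cokernel of $\cS(Y_1)\to\cS(Y_2)$ is torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_b$ be the cofibre of $\Sigma^\infty(Y_{1,b})_+\to\Sigma^\infty(Y_{2,b})_+$. The cokernel embeds in the group of homotopy classes of sections of $b\mapsto C_b$. In case (1), $C_b$ is $2n$-connected, so this group vanishes. In case (2), the map $Y_{1,b}\to Y_{2,b}$ is also an isomorphism on homology modulo every prime, by the Serre spectral sequence of the principal $G'$-bundles. Hence every prime acts invertibly on the connective spectrum $C_b$, and so on its sections.
\end{proof}

\section{Holomorphic volume forms on open manifolds}\label{ss:4}

The topological core of the article is the following statement. Its proof occupies \S\ref{ss:5}.

\begin{theorem}\label{th:lifting}
Every $G$-bundle over a CW complex of dimension at most $2n-1$ is the normal bundle of a $\Gamma$-structure.
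\end{theorem}

Granting it, we solve the first of the three equations, with control of the periods.

\begin{theorem}\label{th:volume}
Let $M$ be an open manifold of dimension $2n$ with an $\SU(n)$-structure and complex line bundles $\cL_1,\dots,\cL_r$, and let $\pi\colon P\to M$ be the resulting principal $G$-bundle. For $a\in\rH^n(M,\C)$, the following are equivalent.
\begin{enumerate}
\item There is a complex structure on $M$ with a holomorphic volume form $\Omega$ in the given homotopy class, such that $[\Omega]=a$ and every $\cL_j$ admits a holomorphic structure.
\item The class $a$ lies in the image of $\pi_*\colon\rH^{n+\dim G}(P,\C)\to\rH^n(M,\C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Then $P$ is a reduction of a holomorphic principal $G_\C$-bundle $P_\C$. Let $\zeta$ be the invariant holomorphic volume form on $G_\C$ with $\int_G\zeta=1$. In a local holomorphic trivialization of $P_\C$, consider the form $\Omega\wedge\zeta$. A change of trivialization alters $\zeta$ by terms containing a holomorphic $1$-form from the base, and these are killed by $\Omega$. So $\Omega\wedge\zeta$ is a global holomorphic form of top degree on $P_\C$, and in particular it is closed. Its integral along the fibres of $P$ is $\Omega$. This gives (2).

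Assume (2). Replace $M$ by a homotopy equivalent complex $Z$ of dimension at most $2n-1$. Let $Y=P\times_GF\to Z$ be the pullback of $\nu$. By Lemma \ref{le:realize}, it suffices to find a section of $Y$ that pulls $v$ back to $a$. Theorem \ref{th:lifting} gives some section $s$. By Lemma \ref{le:realize} and the implication already proved, $s^*v$ lies in the image of $\pi_*$. So we may write
\[
a-s^*v=\pi_*\alpha,\qquad\alpha\in\rH^{n+\dim G}(P,\C).
\]

Let $\Lambda$ be a Moore space whose reduced integral homology is the group $\C$ in degree $n$. By Lemma \ref{le:connected}, there is a map $\kappa\colon\Lambda\to F$ such that $\kappa^*v$ is the identity of $\C$. Since $\C$ is a rational vector space, $\kappa^*v$ identifies the fibre of $\Sigma^\infty\Lambda_+\to\mathbb S$ with $\Sigma^nH\C$. The map $P\times\Lambda\to P\times_GF$ defined by $\kappa$ thus induces fibrewise maps
\[
\iota_z\colon(P_z)_+\wedge\Sigma^nH\C\to\Sigma^\infty(Y_z)_+
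\]
with trivial augmentation. The composite $P\times\Lambda\to B\Gamma$ factors through $EG\times\Lambda$, so it pulls $v$ back to $1\otimes\kappa^*v$. In other words, $v\circ\iota_z$ is the map that collapses $P_z$ to a point.

By fibrewise Poincar\'e duality, the homotopy classes of sections of $z\mapsto(P_z)_+\wedge\Sigma^nH\C$ form the group $\rH^{n+\dim G}(P,\C)$, and the collapse induces $\pi_*$. Hence the stable section $s+\iota(\alpha)$ has augmentation $1$ and pulls $v$ back to $a$. By Lemmas \ref{le:connected} and \ref{le:destabilize}, it comes from a section of $Y$.
\end{proof}

\begin{example}
Take $r=0$. In the Serre spectral sequence of $P$, the obstructions to (2) lie in $\rH^{n+k}(M)$ with $k\geq4$. So every class $a$ is allowed when $n\leq4$. In general, (2) forces $a\cup c_j=0$ for all $j>0$, since the Chern classes vanish on $P$. For example, let $n\geq5$ and $M=\mathrm{K3}\times S^n\times\R^{n-4}$. Then $c_2=-p_1/2\neq0$, and every holomorphic volume form, for every complex structure on $M$, has zero period over $S^n$.
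\end{example}

\section{Proof of Theorem \ref{th:lifting}}\label{ss:5}

We keep Notation \ref{no:stable}, and introduce the following groups.
\begin{itemize}
\item $T\subseteq G$ and $T'\subseteq G'$ are the diagonal maximal tori, and $N$ is the normalizer of $T$ in $G$.
\item $T_0\subseteq T$ and $T'_0\subseteq T'$ are the torsion subgroups, and $N_0\subseteq N$ is the subgroup of elements all of whose nonzero entries are roots of unity. These three groups carry the discrete topology. Note that $N_0/T_0=N/T$.
\item For a subtorus $K\subseteq T'$, put $K^+\coloneqq K\cdot T'_0$, regarded as a Lie group with identity component $K$.
\end{itemize}
We call $K$ \emph{generic} if it has dimension $m$ and any $m$ of its $n+m$ weights on $\C^{n+m}$ are linearly independent. Form the homotopy pushouts
\[
Y_K\coloneqq BK^+\cup_{BT_0}BN_0,\qquad Y'\coloneqq BT'\cup_{BT}BN.
\]
The inclusions of groups give maps $Y_K\to Y'\to BG'$. The plan is to find stable sections of $Y'$, lift them to $Y_K$, and transport them to $B\Gamma$. We begin with the last step.

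\begin{lemma}\label{le:model}
Let $K$ be generic. There are a space $Y^\circ$ over $BG'$ and maps $Y_K\leftarrow Y^\circ\to B\Gamma$ over $BG'$, the first of which is $(2n+1)$-connected.
\end{lemma}

\begin{proof}
Let $U\subseteq\C^{n+m}$ be the set of points with at most $n$ vanishing coordinates. Its complement is a union of linear subspaces of real codimension $2n+2$, so $U$ is $2n$-connected. The point $o=(0,\dots,0,1,\dots,1)$, with $n$ zeros, lies in $U$ and is fixed by $G$. It defines a map from $BT_0$ to the Borel construction $U_{hK^+}$. Put
\[
Y^\circ\coloneqq U_{hK^+}\cup_{BT_0}BN_0.
\]
The map $U_{hK^+}\to BK^+$ is $(2n+1)$-connected, and hence so is $Y^\circ\to Y_K$.

Let $\xi_1,\dots,\xi_m$ be a basis of the Lie algebra $\mathfrak k$ of $K_\C$, viewed as vector fields on $\C^{n+m}$. They are independent at every point of $U$, because $K$ is generic. The holomorphic $n$-form
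\[
\eta\coloneqq\iota_{\xi_1}\cdots\iota_{\xi_m}(dz_1\wedge\dots\wedge dz_{n+m})
\]
is invariant under $T'_\C$, and its kernel on $U$ is the tangent space of the $K_\C$-orbits. The affine space $S_0=\C^n\times\{(1,\dots,1)\}$ is transverse to the orbits, and $\eta|_{S_0}$ is a nonzero constant multiple of $dz$. We scale the basis so that this constant is $1$.

Complete $S_0$ to a family of $n$-dimensional complex transversals $S_\alpha$ meeting every orbit, each with a chart in which $\eta$ restricts to $dz$. Put $K^+_\C\coloneqq K_\C\cdot T'_0$. Restricting the action groupoid of $K^+_\C$ on $U$ to $\coprod_\alpha S_\alpha$ gives a Morita equivalent \'etale groupoid $\mathcal G$. In particular, $B\mathcal G\simeq U_{hK^+}$.

An arrow of $\mathcal G$ is a pair $(k,x)$ with $x\in S_\alpha$ and $kx\in S_\beta$. By the implicit function theorem, there is a unique holomorphic germ $\tilde k\colon(S_\alpha,x)\to(K^+_\C,k)$ such that $\tilde k(y)y\in S_\beta$. Put $g(y)\coloneqq\tilde k(y)y$, and let $\gamma$ be the $(\C^\times)^r$-component of $\tilde k$. The differential of $g$ differs from the action of $\tilde k(y)$ by vectors tangent to the orbits, so $g$ preserves $\eta$. We obtain a homomorphism $\mathcal G\to\Gamma$ sending $(k,x)$ to $(g,\gamma)$.

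On the group $T_0$ of arrows at $o\in S_0$, this homomorphism is given by linear maps $g$ and constants $\gamma$ through the inclusion $T_0\subseteq G$. The same formula defines a homomorphism $N_0\to\Gamma$. Together they give a map $Y^\circ\to B\Gamma$.

It remains to compare the two maps to $BG'$. On $U$ there is an equivariant exact sequence of vector bundles
\[
0\to\mathfrak k\to\C^{n+m}\to TU/\mathfrak k\to0,
\]
where the action on $\mathfrak k$ is trivial. It is compatible with the volume forms, by the definition of $\eta$. At $o$ the image of $\mathfrak k$ is $0\times\C^m$, so the sequence there is also $N_0$-equivariant, and it extends over $Y^\circ$. The $r$ line bundles on both sides are associated with the same characters. Hence the $G'$-bundle on $Y^\circ$ is induced from the normal $G$-bundle of the $\Gamma$-structure.
\end{proof}

\begin{lemma}\label{le:modp}
The map $Y_K\to Y'$ induces an isomorphism on homology modulo every prime.
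\end{lemma}

\begin{proof}
The map $B(\Q/\Z)\to B\mathrm U(1)$ has this property, since its homotopy fibre is $B\Q$. Therefore so does $BT_0\to BT$. So does $BN_0\to BN$, by the Serre spectral sequence over $B(N/T)$. Finally, write $T'=K\times K'$. Then $K^+$ is the product of $K$ and the torsion subgroup of $K'$, so $BK^+\to BT'$ has the property too. We conclude by the Mayer--Vietoris sequence.
\end{proof}

\begin{proposition}\label{pr:approx}
For every prime $p$, there are a generic torus $K$ and an element $\sigma\in\cS(Y')$ of degree prime to $p$, such that a nonzero multiple of $\sigma$ comes from $\cS(BK)$.
\end{proposition}

\begin{proof}
The fibre $G/N$ of $BN\to BG$ is a closed manifold of Euler characteristic $1$. The Becker--Gottlieb transfer \cite{BG75}, which is constructed fibrewise, thus gives an element $\tau\in\cS(BN)$ of degree $1$. The map $R\to\rH^*(BG)=\rH^*(BN)$ is bijective in degrees at most $2n+1$. By Lemma \ref{le:rational}, $\tau$ is the only element of degree $1$ in $\cS(BN)_\Q$.

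Let $\mathfrak t$ and $\mathfrak t'$ be the rational cocharacter spaces of $T$ and $T'$, and let $A_0\colon\mathfrak t\to\mathfrak t'$ be the inclusion. Every $A\in\Hom_\Q(\mathfrak t,\mathfrak t')$ induces a ring homomorphism $A^*\colon\rH^*(BT')\to\rH^*(BT)$. Choose a homogeneous basis $y_0=1,y_1,\dots$ of the free $\rH^*(BG)$-module $\rH^*(BT)$, and consider
\[
\Phi_A\colon\bigoplus_iRy_i\to\rH^*(BT),\qquad\sum_ia_iy_i\mapsto\sum_iA^*(a_i)y_i,
\]
in degrees at most $2n+1$. This is a linear map between fixed finite-dimensional spaces. It depends polynomially on $A$ and is bijective for $A=A_0$. So it is bijective for $A$ in a Zariski open neighbourhood $\mathcal U$ of $A_0$.

For $A\in\mathcal U$, define $\beta_A\colon\rH^*(BT)\to\rH^*(B)$ as follows. In degrees at most $2n+1$, let $\beta_A(x)$ be the restriction to $B$ of the coefficient of $y_0$ in $\Phi_A^{-1}(x)$. In higher degrees, let it be zero. Then $\beta_A(1)=1$, and $\beta_A$ is linear for the action of $R$ through $A^*$. As $\rH^*(BT')$ is free over $R$, Lemma \ref{le:rational} lets us regard
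\[
\sigma_A\coloneqq\beta_A\circ A^*
\]
as an element of degree $1$ in the finite-dimensional space $\cS(BT')_\Q$. It has the following properties.
\begin{itemize}
\item The map $A\mapsto\sigma_A$ is a rational function, regular on $\mathcal U$.
\item If $A$ is injective and $K$ is the subtorus with rational cocharacter space $A(\mathfrak t)$, then $\sigma_A$ comes from $\cS(BK)_\Q$. Indeed, $A$ identifies $\rH^*(BK)$ with $\rH^*(BT)$. Lemma \ref{le:rational} applies to $BK$ because $\Phi_A$ is bijective, and $\beta_A$ is the required element.
\item The elements $\sigma_{A_0}$ and $\tau$ have the same image in $\cS(Y')_\Q$. Indeed, $\sigma_{A_0}$ comes from an element of degree $1$ in $\cS(BT)_\Q$, whose image in $\cS(BN)_\Q$ must be $\tau$.
\end{itemize}

Choose a basis of $\cS(BT')_\Q$ consisting of elements of $\cS(BT')$. The coordinates of $\sigma_A-\sigma_{A_0}$ lie in $\Z_{(p)}$ for all $A$ that are $p$-adically close enough to $A_0$. Any $m$ of the $n+m$ weights of $T'$ on $\C^{n+m}$ are independent, since the only relation among these weights is that their sum vanishes. Hence the maps $A$ that define a generic torus form a nonempty Zariski open subset of $\Hom_\Q(\mathfrak t,\mathfrak t')$, and such a subset is $p$-adically dense.

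We may therefore choose $A\in\mathcal U$ defining a generic torus $K$, an integer $d$ prime to $p$, and $\varepsilon\in\cS(BT')$ whose rational class is $d(\sigma_A-\sigma_{A_0})$. Put $\sigma\coloneqq d\tau+\varepsilon\in\cS(Y')$. Its rational class is the image of $d\sigma_A$. So $\sigma$ has degree $d$, and it comes rationally from $BK$.
\end{proof}

We can now prove Theorem \ref{th:lifting}. Fix a prime $p$, and take $K$ and $\sigma$ from Proposition \ref{pr:approx}. The map $BK\to Y'$ factors through $Y_K$, so a nonzero multiple of $\sigma$ lifts to $\cS(Y_K)$. By Lemmas \ref{le:modp} and \ref{le:lift}(2), $\sigma$ itself lifts. By Lemmas \ref{le:model} and \ref{le:lift}(1), it lifts further to $\cS(Y^\circ)$, and then maps to an element of $\cS(B\Gamma)$ of degree prime to $p$.

The degrees of the elements of $\cS(B\Gamma)$ form a subgroup of $\Z$. As $p$ was arbitrary, this subgroup is $\Z$. The homotopy fibre $G'\times_GF$ of $B\Gamma\to BG'$ is $(n-1)$-connected by Lemma \ref{le:connected}. Lemma \ref{le:destabilize} thus gives a lift $s\colon B\to B\Gamma$ of $B\to BG'$. Since $BG\to BG'$ is $(2n+1)$-connected, $\nu\circ s$ is homotopic to the inclusion $B\subseteq BG$. Finally, every map to $BG$ from a complex of dimension at most $2n-1$ factors through $B$ up to homotopy. This completes the proof.

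\section{Ricci-flat metrics on open manifolds}\label{ss:6}

We turn to the remaining two equations. Let $X$ be a complex manifold of dimension $n$ whose underlying smooth manifold $M$ is open. Fix a closed real $(1,1)$-form $\theta$ and a smooth positive volume form $\mu$ on $X$, and a constant $\lambda\geq0$.

\begin{definition}
Let $f\colon M\to X$ be a local diffeomorphism, and let $\phi$ be a smooth real function on an open subset of $M$. Using the complex structure pulled back by $f$, put
\[
\omega(f,\phi)\coloneqq f^*\theta+\ddb\phi,\qquad
\rho(f,\phi)\coloneqq\frac{\omega(f,\phi)^n}{e^{\lambda\phi}f^*\mu}.
\]
We call $(f,\phi)$ a \emph{solution} if $\omega(f,\phi)>0$ and $\rho(f,\phi)=1$. Two local diffeomorphisms are \emph{formally homotopic} if their differentials are homotopic through bundle maps $TM\to TX$ that are isomorphisms on fibres.
\end{definition}

The analytic core of the article is the next theorem, to be proved in \S\ref{ss:7}.

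\begin{theorem}\label{th:ma}
There is a solution $(f,\phi)$ on all of $M$ with $f$ formally homotopic to the identity. Moreover, suppose that $(\mathrm{id},\phi_0)$ is a solution near a point $x_0$, and fix $k\geq0$. Then one can arrange that $f$ is the identity near $x_0$, and that the $k$-jet of $\phi$ at $x_0$ is arbitrarily close to that of $\phi_0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
The necessity in (2) follows from Theorem \ref{th:volume} with $r=0$.

For the existence statements, we first choose a complex structure $X$ on $M$, a holomorphic volume form $\Omega$ in the given homotopy class, and a form $\theta$. In case (1), write the prescribed class as $\sum_{j=1}^rb_jc_1(\cL_j)$ with $b_j\in\R$. Apply Theorem \ref{th:volume} with $a=0$, and let $\theta$ be the same linear combination of Chern forms of hermitian metrics on the $\cL_j$. In case (2), apply Theorem \ref{th:volume} with $r=0$, and put $\theta=0$.

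Take $\lambda=0$ and $\mu=2^{-n}n!\,i^{n^2}\Omega\wedge\overline\Omega$. For $(f,\phi)$ as in Theorem \ref{th:ma}, the pair $(\omega(f,\phi),f^*\Omega)$ is a Calabi--Yau structure. Since $f$ is formally homotopic to the identity, this structure lies in the given homotopy class and has cohomology classes $[\theta]$ and $[\Omega]$.

It remains to arrange full holonomy. Calabi's metric on the canonical bundle of $\mathbb P^{n-1}$ \cite{Cal79} is real analytic with holonomy $\SU(n)$. So at any point, the values of its curvature and of finitely many covariant derivatives span $\mathfrak{su}(n)$ \cite[II.10, III.9]{KN63}. Choose local coordinates in which its normalized parallel volume form is $dz$, and let $\psi$ be a local K\"ahler potential. Choose coordinates near a point $x_0\in X$ in which $\Omega=dz$, and write $\theta=\ddb\psi_0$ there. Then $\phi_0=\psi-\psi_0$ gives a solution near $x_0$.

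Now take $\phi$ close to $\phi_0$ to a sufficiently high order at $x_0$. The curvature of the new metric and its covariant derivatives at $x_0$ still span a space of dimension at least $n^2-1$, and this space lies in the holonomy algebra. As the holonomy group is contained in $\SU(n)$, it equals $\SU(n)$.
\end{proof}

Theorem \ref{th:ma} also strengthens the theorem of \cite{GLA26} recalled in the introduction.

\begin{corollary}\label{co:ke}
Every almost complex structure on an open manifold of dimension $2n\geq4$ is homotopic to a complex structure that carries a K\"ahler metric with $\mathrm{Ric}(\omega)=-\omega$.
\end{corollary}

\begin{proof}
By \cite{GLA26}, we may assume that the structure is integrable. Apply Theorem \ref{th:ma} with $\lambda=1$, any $\mu$, and $\theta=\ddb\log\mu$. Then $\mathrm{Ric}(\omega)=-\ddb\phi-f^*\theta=-\omega$.
\end{proof}

\section{Proof of Theorem \ref{th:ma}}\label{ss:7}

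We need two results from elliptic theory.

\begin{theorem}[{\cite[Theorem 1.1]{GL10}}]\label{th:gl}
Let $(D,\omega)$ be a compact connected hermitian manifold of dimension $n$ with nonempty smooth boundary. Let $\psi$ be a smooth positive function on $D\times\R$, nondecreasing in the second variable, with $\psi(\cdot,0)\leq1$. Then there is $u\in C^\infty(D)$ such that
\[
\omega+\ddb u>0,\qquad(\omega+\ddb u)^n=\psi(\cdot,u)\,\omega^n,\qquad u|_{\partial D}=0.
\]
\end{theorem}

This is the case of the cited theorem in which the subsolution is $0$. No convexity of the boundary is required.

\begin{theorem}[{\cite[\S1]{Sav07}}]\label{th:savin}
Let $\mathcal F(Q,u,x)$ be a continuous function of a real symmetric matrix, a real number and a point of a ball. Suppose that $\mathcal F$ is nondecreasing in $Q$, that it is smooth and uniformly elliptic near $(Q,u)=(0,0)$, and that $\mathcal F(0,0,x)=0$. Then the solutions of $\mathcal F(D^2u,u,x)=0$ with sufficiently small supremum norm are uniformly bounded in $C^{2,\alpha}$ on the ball of half the radius.
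\end{theorem}

Fix a proper Morse function $h\geq0$ on $M$ with no critical point of index $2n$, and put $M_c\coloneqq\{h\leq c\}$. Since $h$ has no local maximum, no component of $M\setminus M_c$ is relatively compact. The following approximation statement is the inductive step.

\begin{proposition}\label{pr:runge}
Let $f\colon M\to X$ be a local diffeomorphism, and let $(f,\phi)$ be a solution near $M_c$. For all $k\geq0$ and $\epsilon>0$, there are a local diffeomorphism $f'\colon M\to X$ and a solution $(f',\phi')$ near $M_{c+1}$ such that
\begin{enumerate}
\item $f'$ is formally homotopic to $f$ by a homotopy that is constant near $M_c$;
\item $\|\phi'-\phi\|_{C^k(M_c)}<\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose regular values $c'$ and $c''$ with $c<c'<c+1<c''$, such that $(f,\phi)$ is a solution near $M_{c'}$.

\emph{Step 1: extension to a subsolution.} Put $t\coloneqq h-c'$. Let $\chi(t)=e^{-1/t}$ for $t>0$ and $\chi(t)=0$ for $t\leq0$. As $t\to0^+$, the function $\chi''$ tends to $0$, and both $\chi$ and $\chi'$ are $o(\chi'')$. Hence
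\[
\rho(f,\phi+\chi(t))=1+\chi''(t)\left(\tr_{\omega(f,\phi)}(i\partial t\wedge\bar\partial t)+o(1)\right).
\]
The trace is positive along $t=0$, because $c'$ is a regular value. So for some $t_0>0$, the pair $(f,\phi+\chi(t))$ satisfies $\omega>0$ and $\rho>1$ on $\{0<t<2t_0\}$.

Let $\mathcal R\subseteq J^2(M,X\times\R)$ be the relation requiring that the first component be a local diffeomorphism, that $\omega>0$ and that $\rho>1$. It is open and invariant under local diffeomorphisms of $M$. For our fixed $f$, the admissible $2$-jets of the second component at any point form a nonempty convex open set, by the concavity of $\log\det$. A partition of unity therefore extends the $2$-jet of $(f,\phi+\chi(t))$ from a neighbourhood of $\{0<t\leq t_0\}$ to a section of $\mathcal R$ over $M\setminus M_{c'}$ lying over the jet of $f$.

Apply Theorem \ref{th:gromov} on $M\setminus M_{c'}$, relative to $\{0<t\leq t_0\}$. We obtain a smooth pair $(f_1,\phi_1)$ on $M$ that agrees with $(f,\phi)$ on $M_{c'}$, with $f_1$ formally homotopic to $f$ relative to $M_{c'}$. Write $\omega\coloneqq\omega(f_1,\phi_1)$ and $\rho\coloneqq\rho(f_1,\phi_1)$. Then
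\[
\omega>0\ \text{ and }\ \rho\geq1\ \text{ on }M,\qquad\rho=1\ \text{ on }M_{c'}.
\]
For the rest of the proof, $M$ carries the complex structure pulled back by $f_1$.

\emph{Step 2: thin domains.} Choose a smooth function $b\geq0$ that vanishes on an open set $V$ with $M_c\subseteq V\subseteq M_{c'}$, and equals $1$ outside $M_{c'}$. Let $\Psi_s$, for $s\geq0$, be the flow of $-b\nabla h$. Since $h$ is proper, the $\Psi_s$ are embeddings of $M$ into itself, and they fix $V$ pointwise. The smooth compact domains $D_s\coloneqq\Psi_s(M_{c''})$ decrease with $s$ and contain $V$.

Suppose that a point outside $M_{c'}$ lies in every $D_s$. Its upward gradient line then stays in $M_{c''}$, and so converges to a critical point. Such points lie on finitely many submanifolds of dimension at most $2n-1$. Therefore
\begin{equation}\label{eq:thin}
\lim_{s\to\infty}\vol(D_s\setminus M_{c'})=0.
\end{equation}

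\emph{Step 3: the Dirichlet problem.} Every component of $D_s$ has nonempty boundary. By Theorem \ref{th:gl}, there is $u_s\in C^\infty(D_s)$ with
\[
\omega+\ddb u_s>0,\qquad(\omega+\ddb u_s)^n=\rho^{-1}e^{\lambda u_s}\omega^n,\qquad u_s|_{\partial D_s}=0.
\]
Thus $(f_1,\phi_1+u_s)$ is a solution on $D_s$. Since $0$ is a subsolution and $\lambda\geq0$, the comparison principle gives $u_s\geq0$. Put $\Delta\coloneqq\tr_\omega\ddb$. The inequality of arithmetic and geometric means gives
\[
\Delta u_s\geq n\rho^{-1/n}-n\geq-n\mathbf 1_{D_s\setminus M_{c'}}.
\]
Let $w_s\geq0$ solve $\Delta w_s=-n\mathbf 1_{D_s\setminus M_{c'}}$ on the fixed domain $D_0$, with zero boundary values. By the maximum principle on $D_s$ and the $W^{2,2n}$ estimate on $D_0$,
\[
0\leq u_s\leq w_s\leq C\vol(D_s\setminus M_{c'})^{1/(2n)}\qquad\text{on }D_s,
\]
with $C$ independent of $s$. By \eqref{eq:thin}, $u_s$ tends to $0$ uniformly.

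\emph{Step 4: smooth convergence.} On a coordinate ball in $V$ we have $\rho=1$. So $u_s$ solves the fixed equation
\[
{\det}_+(\omega_{j\bar l}+u_{j\bar l})-e^{\lambda u}\det(\omega_{j\bar l})=0,
\]
where $\det_+$ is the determinant on semipositive hermitian matrices and is zero on all others. This equation satisfies the hypotheses of Theorem \ref{th:savin}. Hence, for large $s$, the $u_s$ are locally bounded in $C^{2,\alpha}$ on $V$. By the Schauder estimates they are locally bounded in every $C^l$. As they tend to $0$ uniformly, they tend to $0$ in $C^k(M_c)$.

For $s$ large, put $f'\coloneqq f_1\circ\Psi_s$ and $\phi'\coloneqq(\phi_1+u_s)\circ\Psi_s$. This is a solution on $M_{c''}$, and it satisfies (1) and (2).
\end{proof}

We finish the proof of Theorem \ref{th:ma}. If no local solution is prescribed, start with $f_0=\mathrm{id}$ and $c<0$, so that $M_c$ is empty. Otherwise, choose $h$ so that its minimum is attained only at $x_0$. Then start with $(\mathrm{id},\phi_0)$ and with $c$ slightly larger than $h(x_0)$.

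Fix $\epsilon>0$. Proposition \ref{pr:runge} inductively gives solutions $(f_j,\phi_j)$ near $M_{c+j}$. Here $f_{j+1}$ is formally homotopic to $f_j$ by a homotopy that is constant near $M_{c+j}$, and
\[
\|\phi_{j+1}-\phi_j\|_{C^{k+j}(M_{c+j})}<2^{-j-1}\epsilon.
\]
On every compact set, the maps $f_j$ and the homotopies between them are eventually constant. They define a local diffeomorphism $f\colon M\to X$ that is formally homotopic to the identity and equal to it on $M_c$. The $\phi_j$ converge in $C^\infty_{\mathrm{loc}}$ to a function $\phi$ with $\|\phi-\phi_0\|_{C^k(M_c)}<\epsilon$. In the limit, $\omega(f,\phi)\geq0$ and $\rho(f,\phi)=1$, which forces $\omega(f,\phi)>0$. This proves Theorem \ref{th:ma}, and with it Theorem \ref{th:main}.

\begin{thebibliography}{GLA26}

\bibitem[Ada79]{Ada79} M. Adachi, \emph{Construction of complex structures on open manifolds}, Proc. Japan Acad. Ser. A \textbf{55} (1979).

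\bibitem[BG75]{BG75} J. C. Becker and D. H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975).

\bibitem[BH72]{BH72} R. Bott and J. Heitsch, \emph{A remark on the integral cohomology of $B\Gamma_q$}, Topology \textbf{11} (1972).

\bibitem[Cal79]{Cal79} E. Calabi, \emph{M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979).

\bibitem[Cox95]{Cox95} D. A. Cox, \emph{The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. \textbf{4} (1995).

\bibitem[CJ98]{CJ98} M. Crabb and I. James, \emph{Fibrewise homotopy theory}, Springer, 1998.

\bibitem[EM02]{EM02} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem[GLA26]{GLA26} \emph{The Gromov--Landweber--Adachi problem concerning complex structures on open manifolds}, preprint (2026), arXiv:2612.37064.

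\bibitem[Gro69]{Gro69} M. Gromov, \emph{Stable mappings of foliations into manifolds}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969).

\bibitem[Gro86]{Gro86} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[GL10]{GL10} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. \textbf{225} (2010), arXiv:0910.1851.

\bibitem[Hae71]{Hae71} A. Haefliger, \emph{Homotopy and integrability}, Manifolds--Amsterdam 1970, Lecture Notes in Math. \textbf{197}, Springer, 1971.

\bibitem[KW07]{KW07} J. R. Klein and E. B. Williams, \emph{Homotopical intersection theory I}, Geom. Topol. \textbf{11} (2007).

\bibitem[KN63]{KN63} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry, I}, Interscience, 1963.

\bibitem[Lan74]{Lan74} P. S. Landweber, \emph{Complex structures on open manifolds}, Topology \textbf{13} (1974).

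\bibitem[Mee00]{Mee00} L. Meersseman, \emph{A new geometric construction of compact complex manifolds in any dimension}, Math. Ann. \textbf{317} (2000).

\bibitem[Mil83]{Mil83} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem[Mos65]{Mos65} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).

\bibitem[Phi67]{Phi67} A. Phillips, \emph{Submersions of open manifolds}, Topology \textbf{6} (1967).

\bibitem[Sav07]{Sav07} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007).

\bibitem[TY90]{TY90} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation. I}, Comm. Pure Appl. Math. \textbf{31} (1978).

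\end{thebibliography}

\end{document}
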